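# On the Funk transform and the Zoll deformations of spheres whose equators are minimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the integration of functions over the equators of $S^n$ with respect to the area induced by an arbitrary Riemannian metric. This transform is always bijective on even functions. As a consequence, every metric on $S^3$ with minimal equators, and in particular every left-invariant metric, has a conformal Zoll deformation in the direction of each odd function. In higher dimensions we give a necessary and sufficient condition for the same conclusion. On $\mathbf RP^n$, each conformal class near a metric with minimal hyperplanes contains a locally unique normalized Zoll metric.

**Contents**

Introduction
Notation and preliminary remarks
1. A maximum principle
2. Weighted Funk transforms
3. Tame inverses
4. Jacobi fields on the equators
5. The reduced area function
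6. Existence theorem on the sphere
7. The case of the projective space

## Introduction

Let $\Sigma_v=\{x\in S^n\mid x\cdot v=0\}$ be the equator with pole $v$. The Funk transform
$$Rf(v)=\int_{\Sigma_v}f(x)\,dx$$
annihilates the odd functions and is bijective on the smooth even ones. This fact governs the deformations of the round $S^2$ through metrics with closed geodesics. Funk [6] observed that the first variation of the conformal factor has to be odd up to a constant, and Guillemin [8] proved that every odd function occurs.

Ambrozio, Marques and Neves [3] extended Guillemin's theorem to the round $S^n$, with closed geodesics replaced by a *Zoll family*. This is a smooth family of embedded minimal $(n-1)$-spheres, parametrized by $\mathbf RP^n$, such that each tangent hyperplane is tangent to exactly one member. Equivariant versions, and examples on $\mathbf RP^n$, were obtained by Ambrozio and Guajardo [2].

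The paper [3] also classifies the metrics *with minimal equators*, for which the $\Sigma_v$ themselves form a Zoll family. They correspond to the positive definite Killing 2-tensors of the round sphere. They may be very far from round: all left-invariant metrics on $S^3$ are among them, including some of negative scalar curvature. The transform attached to a metric $g$ is
$$F_gf(v)=\int_{\Sigma_v}f\,dA_g .$$
In his survey [1], Ambrozio raises the problem of establishing the general properties of $F_g$ for metrics with minimal equators, as a step toward understanding the space of Zoll metrics. Here we determine its kernel and range, and then describe the Zoll deformations of these metrics.

The difficulty is that $F_g$ is a Funk transform with a weight depending on both $x$ and $v$. Ellipticity shows only that its kernel on even functions is finite-dimensional (cf. Quinto [11]). There are smooth positive weights for which this kernel is not zero (Boman [4], Goncharov and Novikov [7]). The theorem of Boman and Quinto [5] on analytic weights requires the function to vanish near some hyperplane, so it does not apply here. Our results are as follows.

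**1** (cf. Theorem 2.4, Corollary 2.5). *For every Riemannian metric $g$ on $S^n$, $n\ge2$, the transform $F_g$ is bijective on the smooth even functions. If $g$ has minimal equators, the kernel of $F_g$ is the space of odd functions.*

Now let $g$ have minimal equators and let $n\ge3$. Moving $v$ produces an $n$-dimensional space of Jacobi fields on $\Sigma_v$. We call $g$ *nondegenerate* if no equator has any further Jacobi field.

**2** (Propositions 4.3, 4.4). *If $n=3$, then $g$ is nondegenerate. For each $n\ge4$ there are degenerate examples, and the Morse index of an equator can be arbitrarily large.*

**3** (Theorem 6.1, Corollary 6.2). *Let $g$ be nondegenerate. A symmetric 2-tensor $h$ is the initial velocity of a Zoll deformation of $g$ if and only if $\int_{\Sigma_v}\operatorname{tr}_{\Sigma_v}h\,dA_g$ does not depend on $v$. For $h=2fg$ this means that $f$ is odd up to a constant. If $g$ is degenerate, some odd function is obstructed.*

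Thus the theorem of Funk and Guillemin holds at every metric on $S^3$ with minimal equators. On the projective space no hypothesis of nondegeneracy is needed.

**4** (Theorem 7.1). *Let $g$ be a metric on $\mathbf RP^n$, $n\ge3$, with minimal hyperplanes. Every conformal class close to that of $g$ contains a metric with a Zoll family of minimal projective hyperplanes. This metric is locally unique up to scale.*

The paper is arranged in the following way. Section 1 contains the main observation. The weight of $F_g$ is a positive average of the functions $v\mapsto|v\cdot e|$, and because of this the adjoint transform obeys a maximum principle. The tools used there, the logarithmic cosine transform (see [12]) and the sign of a second-difference integral at an extremum, are classical. Section 2 proves the result 1, and Section 3 shows that it is stable under perturbation of the equators. Section 4 treats the result 2. The results 3 and 4 are proved in Sections 5–7 by the Nash–Moser theorem. The plan of constructing a tame right inverse from an elliptic normal operator is due to Guillemin [8], and in higher dimensions to Ambrozio, Marques and Neves [3]. Zoll families which are far from the family of equators are not considered.

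## Notation and preliminary remarks

We write $S=S^n\subset\mathbf R^{n+1}$ and $Z=\{(x,v)\in S\times S\mid x\cdot v=0\}$. Measures $dx,dv,\dots$ are the round ones, $\nabla$ is the round connection, and determinants of tensors are taken with respect to the round metric. The subscript "ev" denotes even functions. We take for granted that $R$ is bijective on $C^\infty_{\rm ev}(S)$ ([6], [12]).

The *graph* of a function $u$ on $\Sigma_v$ is the hypersurface formed by the points $(x+u(x)v)/\sqrt{1+u(x)^2}$. If $\Phi\in C^\infty(Z)$ is odd in $v$, we denote the graph of $\Phi(\cdot,v)$ by $\Sigma_v(\Phi)$. Then $\Sigma_{-v}(\Phi)=\Sigma_v(\Phi)$.

If $\Phi$ is $C^2$-small, each tangent hyperplane of $S$ is tangent to exactly one of these graphs. Indeed, the map sending $(x,\pm v)$ to the corresponding tangent hyperplane is $C^1$-close to a diffeomorphism. A *Zoll deformation* of $g$ is a smooth curve of metrics $g_t$ with $g_0=g$, together with a smooth curve $\Phi_t$ with $\Phi_0=0$, such that all the $\Sigma_v(\Phi_t)$ are minimal for $g_t$.

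Neighborhoods refer to the $C^\infty$ topology, and $|\cdot|_s$ is the $C^s$ norm. We use the terminology of Hamilton [9] and the following facts from that paper.

**(H1)** On closed manifolds, nonlinear differential operators, composition of maps and inversion of diffeomorphisms are smooth tame maps (Part II, §2). If a smooth tame family of linear maps has a continuous tame family of inverses, then the latter is smooth tame (Theorem II.3.1.1).

**(H2)** Let $P$ be a smooth tame map from an open subset of a tame Fréchet space to another such space. If $DP$ has a smooth tame family of inverses, then $P$ is locally invertible, with smooth tame inverse (Theorem III.1.1.1). If $DP$ has a smooth tame family of right inverses, then $P$ is locally surjective and has smooth tame local right inverses (Theorem III.1.1.3).

Each Fréchet space to which we apply (H2) is the image of a tame projection in a space of smooth sections over a closed manifold, and is therefore tame.

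## 1. A maximum principle

Throughout Sections 1–3 we assume $n\ge2$. For $\mu\in C^\infty_{\rm ev}(S)$ put
$$m=\int_S\mu\,dv,\qquad \varphi(y)=\int_S\log|y\cdot v|\,\mu(v)\,dv\quad(y\in S),$$
$$I(x,e)=\int_{\Sigma_x}|v\cdot e|\,\mu(v)\,dv\qquad((x,e)\in Z).$$
The function $\varphi$ is smooth, being the convolution of $\mu$ with an integrable kernel.

**Lemma 1.1.** *Let $c(\theta)=\cos\theta\,x+\sin\theta\,e$. Then*
$$\pi^2I(x,e)=\pi m+\int_0^{\pi/2}\frac{\varphi(c(\theta))+\varphi(c(-\theta))-2\varphi(x)}{\sin^2\theta}\,d\theta. \tag{1.1}$$

*Proof.* Write $v=s\,c(\alpha)+\sqrt{1-s^2}\,z$, where $0\le s\le1$ and $z$ is a unit vector orthogonal to $x$ and $e$. Then $dv=s(1-s^2)^{(n-3)/2}\,ds\,d\alpha\,dz$. Put
$$p(\alpha)=\iint\mu\big(s\,c(\alpha)+\sqrt{1-s^2}\,z\big)\,s(1-s^2)^{(n-3)/2}\,ds\,dz .$$
This function is smooth, and it has period $\pi$ because $\mu$ is even. So $p=\sum_j p_je^{2ij\alpha}$ with rapidly decreasing coefficients, and $p_0=m/2\pi$.

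On the half of $\Sigma_x$ where $v\cdot e>0$ we have $\alpha=\pi/2$ and $v\cdot e=s$, and the area element is $(1-s^2)^{(n-3)/2}ds\,dz$. Therefore
$$I(x,e)=2p(\pi/2)=2\sum_j(-1)^jp_j .$$

Next, $\log|c(\theta)\cdot v|=\log s+\log|\cos(\theta-\alpha)|$, and
$$\log|2\cos\beta|=\sum_{j\ge1}\frac{(-1)^{j+1}}j\cos2j\beta .$$
It follows that
$$\varphi(c(\theta))=\text{const}+\pi\sum_{j\ne0}\frac{(-1)^{j+1}}{|j|}\,p_je^{2ij\theta}.$$
We have $e^{2ij\theta}+e^{-2ij\theta}-2=-4\sin^2j\theta$ and $\int_0^{\pi/2}\sin^2j\theta/\sin^2\theta\,d\theta=\pi|j|/2$. Hence the integral in (1.1) equals $2\pi^2\sum_{j\ne0}(-1)^jp_j$. Adding $\pi m=2\pi^2p_0$ gives the formula. ∎

**Proposition 1.2.** *If $\mu\ne0$ and $m\ge0$, there is $x\in S$ such that the function $I(x,\cdot)$ on $\Sigma_x$ is nonnegative and not identically zero.*

*Proof.* Let $x$ be a minimum point of $\varphi$. By (1.1), $I(x,e)\ge0$ for every $e$. Suppose that $I(x,\cdot)\equiv0$. Then $m=0$, and $\varphi$ is constant on each great circle through $x$. So $\varphi$ is constant on $S$, and (1.1) shows that $I$ vanishes on all of $Z$. Integrating in $e$ we get $R\mu=0$, whence $\mu=0$. ∎

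By a *weight* we mean a smooth function $W(x,v)$ on $S\times S$ which is even in $v$. We call it *zonoidal* if for each $x$ there is a finite positive measure $\nu_x$, whose support is the whole of $\Sigma_x$, such that
$$W(x,v)=\int_{\Sigma_x}|v\cdot e|\,d\nu_x(e)\qquad(v\in\Sigma_x).$$
A zonoidal weight is positive on $Z$.

**Corollary 1.3.** *Let $W$ be zonoidal and $\mu\in C^\infty_{\rm ev}(S)$. If*
$$\int_{\Sigma_x}\big(W(x,v)+W(-x,v)\big)\mu(v)\,dv=0$$
*for every $x$, then $\mu=0$.*

*Proof.* Changing the sign of $\mu$, we may assume $m\ge0$. The integral equals $\int I(x,e)\,d(\nu_x+\nu_{-x})(e)$. If $\mu\neq0$, it is positive at the point given by Proposition 1.2. ∎

## 2. Weighted Funk transforms

We shall need to perturb the equators as well as the weight. We begin with a remark on fibre integrals.

**Lemma 2.1.** *Let $X\to Y$ be the unit sphere bundle of a Euclidean vector bundle of rank at least two over a closed manifold, and let $\omega$ be a section of $X$. Let $b,\theta\in C^\infty(X)$, with $\theta$ near the function $x\cdot\omega$. Then the fibre integral $\int b\,\delta(\theta)\,dx\in C^\infty(Y)$ is a smooth tame function of $(\theta,b)$.*

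*Proof.* Put $N(x)=x+(\theta(x)-x\cdot\omega)\omega$ and $D=N/|N|$. Then $D$ is a fibre-preserving diffeomorphism close to the identity, and $\theta=|N|\,(D\cdot\omega)$. With $\operatorname{Jac}$ denoting the fibrewise Jacobian,
$$\int b\,\delta(\theta)\,dx=\int_{x\cdot\omega=0}\frac{b}{|N|\operatorname{Jac}D}\circ D^{-1}\,dx. \tag{2.1}$$
Now apply (H1). ∎

Let $\psi(y,v)$ be a function on $S\times S$ which is odd in $v$ and near $\psi_0=y\cdot v$. For a weight $W$ put
$$R_{\psi,W}f(v)=\int_S\delta(\psi(y,v))W(y,v)f(y)\,dy,\qquad
R^t_{\psi,W}\mu(y)=\int_S\delta(\psi(y,v))W(y,v)\mu(v)\,dv .$$
By Lemma 2.1 both are smooth tame in all their arguments. The function $R_{\psi,W}f$ is even. We abbreviate $R_{\psi_0,W}$ to $R_W$.

The composition of two such transforms belongs to the following class. For $k\in C^\infty(Z\times\mathbf R/2\pi\mathbf Z)$ and even $\mu$, let $T(k)\mu$ be the even part of the function
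$$v\longmapsto\int_0^\pi\!\!\int_{\Sigma_v}k(v,\omega,r)\,\mu(w)\sin^{n-2}r\,d\omega\,dr,\qquad w=\cos r\,v+\sin r\,\omega. \tag{2.2}$$

**Lemma 2.2.** *$T(k)$ is a classical pseudodifferential operator of order $1-n$ on $\mathbf RP^n$. The map $k\mapsto T(k)$ is continuous into the space of bounded operators $L^2_{\rm ev}\to H^{n-1}_{\rm ev}$.*

*Proof.* Since $dw=\sin^{n-1}r\,d\omega\,dr$, the kernel of (2.2) is $k/\sin r$. It is smooth away from $w=\pm v$, and these two points are identified in $\mathbf RP^n$. In normal coordinates at either of them, Taylor's formula in $r$ expands the kernel into homogeneous terms of degrees $-1,0,1,\dots$. Such a kernel defines a classical operator of order $1-n$, whose principal symbol is the Fourier transform of the term of degree $-1$ ([13], Chapter 7, §2).

Schur's test gives $\|T(k)\|_{L^2\to L^2}\le C|k|_0$. The second assertion then follows from the closed graph theorem. ∎

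**Proposition 2.3.** *Let $W$ and $W'$ be weights.*

(1) *On even functions, $R_{\psi,W}R^t_{\psi,W'}=T(k)$, where $k$ is a smooth tame function of $(\psi,W,W')$.*

(2) *If $\psi=\psi_0$ and $W,W'>0$ on $Z$, then $T(k)$ is elliptic and has index zero.*

*Proof.* (1) By (2.1) we may write
$$R_{\psi,W}f(v)=\int_{\Sigma_v}b(x,v)f(y(x,v))\,dx .$$
Here $x\mapsto y(x,v)$ parametrizes $\{\psi(\cdot,v)=0\}$, and $y$ and $b$ are smooth tame in $(\psi,W)$.

Let $w$ be as in (2.2). Since $\psi$ is odd in its second argument, $\psi(y(x,v),w)$ vanishes at $r=0$ and at $r=\pi$. Thus
$$\psi(y(x,v),w)=\sin r\cdot\theta(x,v,\omega,r).$$
Division by $\sin r$ is linear and loses one derivative, so $\theta$ is smooth tame in $\psi$. For $\psi=\psi_0$ we have $\theta=x\cdot\omega$. Hence, for $\psi$ near $\psi_0$, neither $d_x\theta$ nor $d_\omega\theta$ vanishes on $\{\theta=0\}$.

For $0<r<\pi$ we have $\delta(\psi)=\delta(\theta)/\sin r$. Exchanging the order of integration, we obtain (2.2) with
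$$k(v,\omega,r)=\int_{\Sigma_v}b(x,v)\,W'(y(x,v),w)\,\delta(\theta)\,dx .$$
Lemma 2.1 applies to this integral.

(2) Put $a=WW'$. Each of the points $w=\pm v$ contributes to the kernel the leading term
$$z\longmapsto\int_{\Sigma_v}a(x,v)\,\delta(x\cdot z)\,dx\qquad(z\in v^\perp).$$
Its Fourier transform is
$$(2\pi)^{n-1}|\xi|^{1-n}\big(a(\xi/|\xi|,v)+a(-\xi/|\xi|,v)\big).$$
So the principal symbol is positive, which proves both assertions. ∎

**Theorem 2.4.** *If $W$ is zonoidal, then $R_W$ is a bijection of $C^\infty_{\rm ev}(S)$, and $R_WR:L^2_{\rm ev}\to H^{n-1}_{\rm ev}$ is an isomorphism.*

*Proof.* Since $R=R^t_{\psi_0,1}$, the operator $R_WR$ is elliptic of index zero by Proposition 2.3. Let $\mu$ be an even distribution annihilating its range. By ellipticity $\mu$ is smooth. As $R$ is bijective on $C^\infty_{\rm ev}(S)$, we have
$$0=\int_S\mu\,R_Wf\,dv=\int_Sf(x)\int_{\Sigma_x}W(x,v)\mu(v)\,dv\,dx$$
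for every smooth even $f$. Corollary 1.3 gives $\mu=0$. Hence $R_WR$ is an isomorphism $L^2_{\rm ev}\to H^{n-1}_{\rm ev}$. By elliptic regularity it is bijective on $C^\infty_{\rm ev}(S)$, and then so is $R_W$. ∎

**Corollary 2.5.** *For every Riemannian metric $g$ on $S$, the transform $F_g$ is bijective on $C^\infty_{\rm ev}(S)$. If $g$ is antipodally invariant, the kernel of $F_g$ in $C^\infty(S)$ consists of the odd functions.*

*Proof.* Regard $v\in\Sigma_x$ as a covector at $x$, and let $|v|_g$ be its norm. By the coarea formula, $dA_g=(\det g)^{1/2}|v|_g\,dx$ on $\Sigma_v$. Up to a dimensional constant, $|v|_g$ is the average of $|v\cdot e|$ over the $g$-unit sphere of $T_xS$. So the weight is zonoidal, and Theorem 2.4 applies. If $g$ is antipodally invariant, the weight is even in $x$, and odd functions are annihilated. ∎

*Remark.* Two conformal metrics $g$ and $e^{2\rho}g$ on $\mathbf RP^n$ which give every hyperplane the same area must coincide, since $F_g(e^{(n-1)\rho}-1)=0$. Also, viewing $\mathbf R^n$ as an affine chart, we see that a function in $C_c^\infty(\mathbf R^n)$ is determined by its integrals over hyperplanes with respect to the area of any given Riemannian metric.

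## 3. Tame inverses

Let $G=SO(n+1)$, and let $X_i$ be an orthonormal basis of its Lie algebra. For a unitary representation $E$ of $G$, we grade the space $E^\infty$ of smooth vectors by
$$\|u\|_s=\Big\|\Big(1-\sum X_i^2\Big)^{s/2}u\Big\| .$$
These norms are logarithmically convex in $s$. For integral $s$ they are equivalent to $\sum_{|\alpha|\le s}\|X^\alpha u\|$.

**Lemma 3.1.** *Let $E,F$ be unitary representations of $G$, and let $\mathcal K$ be the space of smooth sections of a $G$-vector bundle over a closed manifold. Let $L$ be a continuous equivariant linear map from $\mathcal K$ to the bounded operators $E\to F$, and suppose that $L(k_0)$ is invertible. Then, for $k$ near $k_0$, the map $L(k):E^\infty\to F^\infty$ is bijective, and $(k,f)\mapsto L(k)^{-1}f$ is smooth tame.*

*Proof.* There is $r$ with $\|L(k)\|\le C|k|_r$. Take $|k-k_0|_{r+1}$ so small that $L(k)^{-1}$ exists and is uniformly bounded. Let $f\in F^\infty$ and $u=L(k)^{-1}f$. For $a\in G$ we have $a\cdot u=L(a\cdot k)^{-1}(a\cdot f)$, which is smooth in $a$. Thus $u\in E^\infty$.

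Applying $X^\alpha$ to $L(k)u=f$, we get
$$\|u\|_s\le C_s\Big(\|f\|_s+\sum_{j=1}^s|k|_{r+j}\|u\|_{s-j}\Big).$$
By interpolation, each term of the sum is bounded by a constant times $|k|_{r+1}\|u\|_{s-1}+|k|_{r+s}\|u\|_0$. Induction on $s$ now yields
$$\|u\|_s\le C_s\big(\|f\|_s+|k|_{r+s}\|f\|_0\big).$$

The bilinear map $(k,u)\mapsto L(k)u$ is tame by the Leibniz rule. Continuity of the inverse follows from $L(k)^{-1}-L(k')^{-1}=L(k)^{-1}L(k'-k)L(k')^{-1}$. We conclude by (H1). ∎

**Proposition 3.2.** *Let $W_0$ be a zonoidal weight, and let $(\psi,W)$ be near $(\psi_0,W_0)$.*

(1) *The map $R_{\psi,W}:C^\infty(S)\to C^\infty_{\rm ev}(S)$ has a smooth tame family of right inverses.*

(2) *If moreover $\psi$ is odd in $y$, and $W_0$ and $W$ are even in $y$, then this is a family of two-sided inverses for the restriction of $R_{\psi,W}$ to even functions.*

*Proof.* (1) Write $R_{\psi,W}R^t_{\psi,1}=T(k)$. At $(\psi_0,W_0)$ this operator is an isomorphism $L^2_{\rm ev}\to H^{n-1}_{\rm ev}$, by Theorem 2.4. The map $T$ is equivariant, so Lemmas 2.2 and 3.1 apply. The required right inverse is $R^t_{\psi,1}T(k)^{-1}$.

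(2) In this case $R^t_{\psi,1}$ takes values in the even functions. We may also interchange $y$ and $v$ in Proposition 2.3, which gives $R^t_{\psi,1}R_{\psi,W}=T(k')$ on even functions. At $(\psi_0,W_0)$ this operator is $RR_{W_0}$. It is elliptic of index zero and injective, hence invertible. So $T(k')$ remains invertible nearby, and $R_{\psi,W}$ is injective on even functions. ∎

## 4. Jacobi fields on the equators

From now on $n\ge3$. A symmetric 2-tensor $K$ on the round sphere is a *Killing tensor* if $K(\dot c,\dot c)$ is constant along each geodesic $c$. The next lemma is due to Ambrozio, Marques and Neves [3]. We include a proof because we need the exact exponent.

**Lemma 4.1.** *A metric $g$ has minimal equators if and only if $K=(\det g)^{-2/(n+1)}g$ is a Killing tensor. In that case $g$ is antipodally invariant.*

*Proof.* Put $C=\nabla^g-\nabla$, $\ell=x\cdot v$ and $N=\operatorname{grad}_g\ell$. Along $\Sigma_v$ we have $\nabla d\ell=0$, so $\operatorname{Hess}_g\ell=-d\ell\circ C$. Hence $\Sigma_v$ is minimal exactly when
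$$g(C(N,N),N)=g(\operatorname{tr}_gC,N)\,g(N,N).$$
Every tangent direction occurs as the direction of such an $N$. Consider the identity
$$(\nabla_Ng)(N,N)=\beta(N)\,g(N,N)\qquad\text{for all }N. \tag{4.1}$$
We have just seen that the equators are minimal if and only if (4.1) holds with $\beta=\alpha$, where $\alpha=2g(\operatorname{tr}_gC,\cdot)$. On the other hand, $K$ is Killing if and only if (4.1) holds with $\beta=\frac2{n+1}\,d\log\det g$.

If (4.1) holds for some 1-form $\beta$, contraction gives $(n+2)\beta=\alpha+2\,d\log\det g$. So the two conditions are equivalent.

A unit speed great circle satisfies $c(t+\pi)=-c(t)$. Therefore Killing tensors are antipodally invariant, and so is $g=(\det K)^{-2/(n-1)}K$. ∎

Let $g$ have minimal equators, and fix $\Sigma=\Sigma_v$. Let $Q(u)=\int_\Sigma u\,J_vu\,dx$ be the second derivative at $s=0$ of the area of the graph of $su$. Here $J_v$ is a symmetric elliptic operator, and its kernel is the space of Jacobi fields. Graphs of linear functions are equators, so the linear functions lie in this kernel. Nondegeneracy means that they exhaust it, for every $v$.

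Let $U\Sigma=\{(x,y)\}$ be the round unit tangent bundle, and let $X$ generate its geodesic flow.

**Proposition 4.2.** *There is a constant $c_n>0$ such that*
$$Q(u)=c_n\int_{U\Sigma}\big((Xu)^2-u^2\big)\,K(y,y)^{-(n+1)/2}\,dy\,dx. \tag{4.2}$$
*Moreover $J_vu=-B^{ij}(\nabla_i\nabla_ju+u\,\delta_{ij})$, where $B=(\det K_\Sigma)^{-1/2}K_\Sigma^{-1}$ and $K_\Sigma$ is the restriction of $K$ to $\Sigma$.*

*Proof.* The $g$-normal component of the variation field $uv$ is $u/|v|_g$, and $|v|_g^2=\det g_\Sigma/\det g$. By the second variation formula, the coefficient of $du\otimes du$ in $Q$ is
$$|v|_g^{-2}(\det g_\Sigma)^{1/2}g_\Sigma^{-1}=\det g\,(\det g_\Sigma)^{-1/2}g_\Sigma^{-1}=B .$$
Computing $\int_{T_x\Sigma}y\otimes y\,e^{-K(y,y)}dy$ in polar coordinates, we find
$$B=c_n\int_{|y|=1}y\otimes y\,K(y,y)^{-(n+1)/2}\,dy .$$

The measure in (4.2) is invariant under the geodesic flow. Integration by parts therefore shows that the right-hand side of (4.2) is the quadratic form of the symmetric operator $-B^{ij}(\nabla_i\nabla_j+\delta_{ij})$.

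This operator and $J_v$ are real and symmetric, and they have the same principal symbol. So they differ by multiplication by a function. Both annihilate all linear functions, so the difference is zero. ∎

**Proposition 4.3.** (1) *Every odd Jacobi field is linear. Hence, if $g$ is degenerate, some equator has a nonzero even Jacobi field.*

(2) *If $n=3$, then $g$ is nondegenerate.*

*Proof.* (1) In (4.2) we may replace $(Xu)^2-u^2$ by its average over the orbits of $X$. An odd function has mean zero on each great circle. By Wirtinger's inequality the average is nonnegative, and it vanishes only if $X^2u+u=0$ on that circle. So $Q(u)=0$ forces $\nabla^2u+u\,\delta=0$, and $u$ is linear. The last statement holds because $J_v$ commutes with the antipodal map.

(2) This is a direct consequence of a theorem of Han, Nadirashvili and Yuan [10]: a function $U\in W^{2,2}_{\rm loc}(\mathbf R^3)$ which is homogeneous of degree one, and which solves a uniformly elliptic equation $a^{ij}\partial_i\partial_jU=0$ with bounded measurable coefficients, is linear. If $J_vu=0$, the homogeneous extension of $u$ to $v^\perp=\mathbf R^3$ satisfies these hypotheses, with $a=B+x\otimes x$ extended homogeneously of degree zero. ∎

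**Proposition 4.4.** *Let $n\ge4$. There are metrics with minimal equators for which one equator has arbitrarily large index, and there are degenerate ones.*

*Proof.* Take $\mathbf C^q\subset v^\perp$ with $q=\lfloor n/2\rfloor\ge2$. Let $P$ be the orthogonal projection of $\Lambda^2\mathbf R^{n+1}$ whose kernel is spanned by the bivectors $z\wedge iz$, $z\in\mathbf C^q$. For $\varepsilon>0$ the formula
$$K_\varepsilon(y,y)=\varepsilon|x\wedge y|^2+|P(x\wedge y)|^2\qquad(y\in T_xS)$$
defines a positive definite Killing tensor, and so a metric with minimal equators.

On $U\Sigma$ the function $|P(x\wedge y)|$ is Lipschitz. It vanishes exactly on
$$\Gamma=\{(x,\pm ix)\mid x\in S^{2q-1}\},$$
which has codimension $2n-2-2q\le n-1$. Hence $|P(x\wedge y)|^{-(n+1)}$ is not integrable. As $\varepsilon\to0$, the measures in (4.2), normalized to have mass one, therefore concentrate on $\Gamma$. By $U(q)$-invariance their projections to $\Sigma$ converge to the uniform measure on $S^{2q-1}$.

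If $u$ is a polynomial in $|z_1|^2$, then $u$ is even and $Xu=0$ on $\Gamma$. So the normalized $Q(u)$ tends to minus the mean of $u^2$ over $S^{2q-1}$. Given $d$, it follows that for small $\varepsilon$ the form $Q$ is negative definite on such polynomials of degree less than $d$. This proves the first assertion.

As $\varepsilon\to\infty$, the tensor $K_\varepsilon/\varepsilon$ tends to the round metric, for which the second eigenvalue of $J_v$ on even functions is positive. For small $\varepsilon$ this eigenvalue is negative. It vanishes at some intermediate value, and the corresponding metric is degenerate. ∎

## 5. The reduced area function

Fix a metric $g$ with minimal equators. By the first variation formula all its equators have the same area $a_0$. We treat two settings at once.

**(S)** $g$ is nondegenerate, $\gamma$ ranges over all metrics near $g$, and $\Phi$ is odd in $v$.

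**(P)** $g$ is arbitrary, $\gamma$ ranges over the antipodally invariant metrics near $g$, and $\Phi$ is odd in $v$ and odd in $x$.

In the setting (P) the graphs are antipodally invariant.

Let $\Pi$ be the $L^2$-projection onto the linear functions on each $\Sigma_v$. Let $\mathcal E$ be the space of $\Phi\in C^\infty(Z)$ with the stated parities and with $\Pi\Phi=0$.

Denote by $A(\gamma,v,u)$ the $\gamma$-area of the graph of $u$, and define $H(\gamma,v,u)$ by
$$D_uA\cdot\dot u=\int_{\Sigma_v}H\dot u\,dx .$$
The graph is minimal if and only if $H=0$. Taking $u=\Phi(\cdot,v)$, we obtain a function $H(\gamma,\Phi)\in C^\infty(Z)$ with the same parities as $\Phi$. It is a smooth function of the 2-jet of $\Phi$ and of the 1-jet of $\gamma$ along the graphs. So it is smooth tame in $(\gamma,\Phi)$.

**Lemma 5.1.** *There is a smooth tame map $\gamma\mapsto\Phi_\gamma\in\mathcal E$, defined near $g$, with $\Phi_g=0$ and $(1-\Pi)H(\gamma,\Phi_\gamma)=0$.*

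*Proof.* Let $F$ be the closure of $\mathcal E$ in $L^2(Z)$. Let $E$ be its completion for the norm $\big(\int_S\|\Phi(\cdot,v)\|^2_{H^2(\Sigma_v)}dv\big)^{1/2}$. As $G$ is transitive on $Z$, we have $E^\infty=F^\infty=\mathcal E$, and both gradings are tamely equivalent to the usual one.

Let $\mathcal K$ be the space of differential operators of order at most two along the fibres $\Sigma_v$ of $Z$. For $k\in\mathcal K$ let $L(k):E\to F$ be $k$ followed by the orthogonal projection onto $F$. Then
$$D_\Phi\big((1-\Pi)H\big)=L(k(\gamma,\Phi)),$$
where $k(\gamma,\Phi)$ is smooth tame and $k(g,0)$ is the family of operators $J_v$.

In the setting (S), $J_v$ is invertible on the complement of the linear functions by hypothesis. In the setting (P), the same holds on odd functions by Proposition 4.3 (1). The inverses are bounded uniformly in $v$, by compactness. So $L(k(g,0))$ is invertible. By Lemma 3.1, the first part of (H2) applies to the map $(\gamma,\Phi)\mapsto(\gamma,(1-\Pi)H(\gamma,\Phi))$. ∎

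We define the *reduced area function* by
$$\mathcal A(\gamma)(v)=A(\gamma,v,\Phi_\gamma(\cdot,v)).$$
The map $\mathcal A$ is smooth tame with values in $C^\infty_{\rm ev}(S)$, and $\mathcal A(g)=a_0$.

To apply Section 3 we need a defining function for the graphs. Extend $\Phi_\gamma$ homogeneously of degree one in $x$. Choose an even cut-off function $\chi$ which equals $1$ on $[-\frac12,\frac12]$ and is supported in $(-\frac34,\frac34)$, and put
$$\psi_\gamma(y,v)=y\cdot v-\chi(y\cdot v)\,\Phi_\gamma\big(y-(y\cdot v)v,\,v\big),\qquad
W_\gamma=\chi(y\cdot v)\,|d_y\psi_\gamma|_\gamma\,(\det\gamma)^{1/2}.$$
For $\gamma$ near $g$, the zero set of $\psi_\gamma(\cdot,v)$ is $\Sigma_v(\Phi_\gamma)$. By the coarea formula, $R_{\psi_\gamma,W_\gamma}f(v)$ is the integral of $f\,dA_\gamma$ over this hypersurface.

**Proposition 5.2.** *For $\gamma$ near $g$ the following hold.*

(1) *If $\mathcal A(\gamma)$ is a constant function, all the $\Sigma_v(\Phi_\gamma)$ are minimal for $\gamma$.*

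(2) *$D\mathcal A(\gamma)h\,(v)=\frac12\int_{\Sigma_v(\Phi_\gamma)}\operatorname{tr}h\,dA_\gamma$, the trace being taken along the hypersurface.*

(3) *The linear map $f\mapsto D\mathcal A(\gamma)(2f\gamma)$ has a smooth tame family of right inverses. In the setting (P), where $f$ is even, these are two-sided inverses.*

*Proof.* (1) Fix $v$. By Lemma 5.1, $H=w\cdot x$ on $\Sigma_v$ for some $w\perp v$. Let $v(s)$ be a curve with $v(0)=v$ and $v'(0)=w$. For small $s$, the hypersurface $\Sigma_{v(s)}(\Phi_\gamma)$ is the graph of a function $u_s$ on $\Sigma_v$. Implicit differentiation of $\psi_\gamma=0$ gives
$$\partial_su_s|_{s=0}=-w\cdot x+O(|\Phi_\gamma|_1|w|).$$
Since the area does not depend on $s$,
$$0=\int_{\Sigma_v}H\,\partial_su_s|_{s=0}\,dx=-\int_{\Sigma_v}(w\cdot x)^2dx+O(|\Phi_\gamma|_1|w|^2).$$
Thus $w=0$ when $\gamma$ is close enough to $g$.

(2) The variation of $\Phi_\gamma$ lies in $\mathcal E$, so it is orthogonal to the linear function $H$. Only the variation of the area element remains.

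(3) By (2), the map in question is $(n-1)R_{\psi_\gamma,W_\gamma}$. We have $\psi_g=\psi_0$, and $W_g$ is zonoidal by the proof of Corollary 2.5. In the setting (P), $\psi_\gamma$ is odd in $y$ and $W_\gamma$ is even in $y$. So Proposition 3.2 applies. ∎

## 6. Existence theorem on the sphere

**Theorem 6.1.** *Let $g$ be a metric on $S^n$, $n\ge3$, with minimal equators, and let $h$ be a smooth symmetric 2-tensor. If $h$ is the initial velocity of a Zoll deformation of $g$, then*
$$\frac12\int_{\Sigma_v}\operatorname{tr}_{\Sigma_v}h\,dA_g\quad\text{is a constant }c. \tag{6.1}$$
*Conversely, suppose that (6.1) holds and that $g$ is nondegenerate, as it always is when $n=3$. Then there is a smooth curve of functions $\sigma_t$ such that $e^{2t^2\sigma_t}(g+th)$ is a Zoll deformation for small $t$.*

*Proof.* In a Zoll deformation the area of $\Sigma_v(\Phi_t)$ is independent of $v$, by the first variation formula. Since $\Sigma_v$ is minimal for $g$, the derivative of this area at $t=0$ is the expression in (6.1).

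For the converse we work in the setting (S). Put $\gamma(t,\sigma)=e^{2t^2\sigma}(g+th)$. By Proposition 5.2 (2), the $t$-derivative of $\mathcal A(\gamma(t,\sigma))$ at $t=0$ is $c$. Hence
$$\mathcal B(t,\sigma)=\frac{\mathcal A(\gamma(t,\sigma))-a_0-tc}{t^2}=\int_0^1(1-s)\,\partial_t^2(\mathcal A\circ\gamma)(st,\sigma)\,ds$$
is a smooth tame map on a neighborhood of $\{0\}\times C^\infty(S)$. It satisfies
$$D_\sigma\mathcal B(t,\sigma)f=D\mathcal A(\gamma)(2f\gamma),\qquad
\mathcal B(0,\sigma)=(n-1)F_g\sigma+\tfrac12D^2\mathcal A(g)(h,h).$$

By Corollary 2.5 there is $\sigma^*$ with $\mathcal B(0,\sigma^*)=0$. By Proposition 5.2 (3), the derivative of the map $(t,\sigma)\mapsto(t,\mathcal B(t,\sigma))$ has a smooth tame family of right inverses near $(0,\sigma^*)$. So, by (H2), this map has a smooth right inverse near $(0,0)$.

Evaluating that right inverse at the points $(t,0)$, we obtain a smooth curve $\sigma_t$ with $\mathcal B(t,\sigma_t)=0$. Thus $\mathcal A(\gamma(t,\sigma_t))$ is the constant $a_0+tc$, and Proposition 5.2 (1) finishes the proof. ∎

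**Corollary 6.2.** *Let $g$ have minimal equators, and let $f\in C^\infty(S)$.*

(1) *If $2fg$ is the initial velocity of a Zoll deformation, then $f$ is the sum of an odd function and a constant.*

(2) *If $g$ is nondegenerate, every such $f$ arises from a Zoll deformation within the conformal class of $g$.*

(3) *If $g$ is degenerate, there is an odd $f$ for which $2fg$ is not the initial velocity of any Zoll deformation.*

*Proof.* For $h=2fg$, the condition (6.1) says that $F_gf$ is constant. Since $F_g1=a_0$, Lemma 4.1 and Corollary 2.5 show that this holds exactly when $f$ is odd up to a constant. So (1) and (2) follow from the theorem.

For (3), take a nonzero even Jacobi field $u$ on some $\Sigma_v$, as in Proposition 4.3. Extend it to a smooth even function $\tilde u$ on $S$, and put $f(y)=(y\cdot v)\,\tilde u(y)$, which is odd. Suppose that $(g_t,\Phi_t)$ is a Zoll deformation with initial velocity $2fg$. Then
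$$\partial_s\big|_{s=0}A(g_t,v,\Phi_t(\cdot,v)+su)=0$$
for all $t$. Differentiating at $t=0$, we get
$$\int_{\Sigma_v}\dot\Phi_0\,J_vu\,dx+(n-1)\,\partial_s\big|_{s=0}\int_{\operatorname{graph}(su)}f\,dA_g=0 .$$
The first term is zero. On the graph of $su$ we have $f=su^2+O(s^2)$, so the second term is $(n-1)\int_{\Sigma_v}u^2dA_g>0$. This is a contradiction. ∎

*Remark.* A left-invariant metric on $S^3$ is a Killing tensor of the round metric and has constant determinant. So it has minimal equators, and (2) applies to it. The deformations in (2) are in general not induced by diffeomorphisms. Indeed, the conformal vector fields of $g$ form a finite-dimensional space, so $2fg$ is a Lie derivative of $g$ only for $f$ in a finite-dimensional space.

## 7. The case of the projective space

Here we work in the setting (P). All metrics and all graphs descend to $\mathbf RP^n$, where the graphs become embedded copies of $\mathbf RP^{n-1}$.

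**Theorem 7.1.** *Let $n\ge3$, and let $g$ be any metric on $S^n$ with minimal equators. There are neighborhoods $\mathcal U$ of $g$ among the antipodally invariant metrics, $\mathcal V$ of $0$ in $C^\infty_{\rm ev}(S)$, and $\mathcal W$ of $0$ among the functions on $Z$ which are odd in each variable, with the following property. For each $\gamma\in\mathcal U$ there is exactly one $\sigma\in\mathcal V$ such that, for some $\Phi\in\mathcal W$, all the $\Sigma_v(\Phi)$ are minimal and of area $a_0$ for $e^{2\sigma}\gamma$. Moreover $\sigma$ depends smoothly on $\gamma$.*

*Proof.* By Proposition 5.2 (3) and the first part of (H2), the map
$$(\gamma,\sigma)\longmapsto(\gamma,\mathcal A(e^{2\sigma}\gamma))$$
is invertible near $(g,0)$. So for $\gamma$ near $g$ there is exactly one small $\sigma$ with $\mathcal A(e^{2\sigma}\gamma)=a_0$, and it depends smoothly on $\gamma$. By Proposition 5.2 (1), this $\sigma$ has the required property.

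It remains to prove the following. If $\gamma'$ is near $g$, if $\Phi$ is small, and if all the $\Sigma_v(\Phi)$ are minimal of area $a_0$ for $\gamma'$, then $\mathcal A(\gamma')=a_0$.

Fix $w\in S$, and consider the map $u\mapsto(1-\Pi)H(\gamma',w,u)$ on the odd $C^{2,\alpha}$ functions on $\Sigma_w$ with $\Pi u=0$. For small $u$ its derivative is close to the invertible operator $J_w$. So the map is injective on a ball about $0$, whose radius is independent of $w$ and of $\gamma'$ near $g$.

For $v$ in a small closed disc about $w$, the hypersurface $\Sigma_v(\Phi)$ is the graph of an odd function $u_v$ on $\Sigma_w$. When $\Phi=0$ we have $u_v(x)=-x\cdot v/(w\cdot v)$, and $v\mapsto\Pi u_v$ maps the disc diffeomorphically onto a neighborhood of $0$ in the space of linear functions. By invariance of the degree, for small $\Phi$ there is still a point $v$ of the disc with $\Pi u_v=0$.

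If the disc and $\mathcal W$ are small enough, and $\gamma'$ is close enough to $g$, then both $u_v$ and $\Phi_{\gamma'}(\cdot,w)$ lie in the ball of injectivity. These choices can be made uniformly in $w$. Both functions solve $(1-\Pi)H=0$, so they coincide. Hence $\mathcal A(\gamma')(w)$ is the area of $\Sigma_v(\Phi)$, which is $a_0$. ∎

## References

[1] L. Ambrozio, *Spheres with minimal equators*, arXiv:2601.01565.

[2] L. Ambrozio and D. Guajardo, *Equivariant constructions of spheres with Zoll families of minimal spheres*, preprint (2025).

[3] L. Ambrozio, F. C. Marques and A. Neves, *Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces*, J. Differential Geom. (2025); arXiv:2112.01448.

[4] J. Boman, *An example of non-uniqueness for a generalized Radon transform*, J. Anal. Math. **61** (1993), 395–401.

[5] J. Boman and E. T. Quinto, *Support theorems for real-analytic Radon transforms*, Duke Math. J. **55** (1987), 943–948.

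[6] P. Funk, *Über Flächen mit lauter geschlossenen geodätischen Linien*, Math. Ann. **74** (1913), 278–300.

[7] F. O. Goncharov and R. G. Novikov, *An example of non-uniqueness for the weighted Radon transforms along hyperplanes in multidimensions*, Inverse Problems **34** (2018).

[8] V. Guillemin, *The Radon transform on Zoll surfaces*, Adv. Math. **22** (1976), 85–119.

[9] R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. (N.S.) **7** (1982), 65–222.

[10] Q. Han, N. Nadirashvili and Y. Yuan, *Linearity of homogeneous order-one solutions to elliptic equations in dimension three*, Comm. Pure Appl. Math. **56** (2003), 425–432.

[11] E. T. Quinto, *The dependence of the generalized Radon transform on defining measures*, Trans. Amer. Math. Soc. **257** (1980), 331–346.

[12] B. Rubin, *Introduction to Radon Transforms*, Cambridge University Press, 2015.

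[13] M. E. Taylor, *Partial Differential Equations II*, Springer, 1996.
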